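\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lie}{\mathcal L}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title{A Gluing Construction\\ for Shrinking Ricci Solitons with Two Ends}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The product of a compact shrinking Ricci soliton $Y$ with a line is a shrinking soliton with two ends, and it has been an open problem whether these products are the only ones that are disconnected at infinity. This paper shows that they are not. There are complete gradient shrinking solitons of dimension eight with two ends, each having quadratic curvature decay and Euclidean volume growth. They are obtained by collapsing a circle in $Y\times\R$, gluing small Schwarzschild necks along one orbit of a symmetry group, and balancing the necks against the obstruction to opening the cylinder into two cones. The cross-section $Y$ is also constructed here. It is a compact shrinking soliton of dimension seven that is neither Einstein nor locally a product.
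\end{abstract}

\section{Introduction and Statement of Results}

\paragraph*{Shrinking Ricci solitons.} A gradient shrinking Ricci soliton, or \emph{shrinker}, is a complete connected Riemannian manifold carrying a function $f$ such that
\[
\Ric+\nabla^2f=\tfrac12 g .
\]
Shrinkers model the singularities of the Ricci flow; see \cite{cao} for a survey. Those with several ends describe singularities that locally disconnect the manifold. The evident examples are the cylinders $Y\times\R$ over compact shrinkers. A basic question, pursued in a series of papers by Munteanu and Wang, is whether \emph{every shrinker with more than one end is such a cylinder}.

The evidence has pointed to a positive answer. The corresponding statement for steady solitons is true \cite{mw1}. Noncompact K\"ahler shrinkers have one end \cite{mw2}, and so do noncompact shrinkers whose scalar curvature is at most one third of the dimension \cite{mw3}. Bounds on the number of ends under other hypotheses are given in \cite{msw,bb}. Round cylinders are moreover isolated among shrinkers \cite{cm,lw}. The non-K\"ahler conical shrinkers of Angenent and Knopf \cite{ak2} have one end. The purpose of this paper is to show that the answer is nevertheless negative.

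\paragraph*{The gluing construction.} A cylinder $Y\times\R$ always has the infinitesimal soliton deformation $(z^2-2)\Ric_Y$, where $z$ is the coordinate on $\R$. This deformation tends to open both ends into cones, but it is obstructed at second order. The obstruction is familiar from the asymptotics of neckpinches \cite{ak1} and lies behind the rigidity theorem of \cite{cm}.

We overcome it with an idea taken from the doubling construction of Butscher and Pacard for constant mean curvature hypersurfaces \cite{bp}. There, small catenoids are placed along an orbit of a symmetry group. Seen from a distance they are Dirac sources for the Jacobi operator, their size is tied to a parameter of the background, and the symmetry removes their own Jacobi fields. Here the catenoid is replaced by the Riemannian Schwarzschild metric. This can be inserted wherever the manifold contains a short circle, so we first divide $Y$ by a large cyclic group. The resulting source cancels the obstruction provided that it has the right sign.

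The hypotheses are as follows. Let $(Y,g_Y,f)$ be a compact shrinker of dimension $d$, normalized by $\int_Yfe^{-f}=0$. Put $\Delta_f:=\Delta-\nabla_{\nabla f}$, and let $L_Y:=\Delta_f+2\Rm$ act on symmetric $2$-tensors, with the convention $\Rm(g)=\Ric$. Let $G$ be a compact group of isometries of $Y$ with identity component $G_0$.
\begin{itemize}
\item[(A)] The centre of $G_0$ contains a torus $S^1_u\times S^1_v$, and $G$ is generated by $G_0$ and an element $\iota$ that conjugates this torus by inversion. The circle $S^1_u$ acts freely on $Y$. The circle $S^1_v$ fixes pointwise a connected $G$-orbit $\Sigma$ of codimension two.
\item[(B)] On $G$-invariant tensors, all eigenvalues of $L_Y$ are less than $\frac32$, the kernel is spanned by $\nabla^2f$, and the eigenspace with eigenvalue $1$ is spanned by $\Ric$.
\item[(C)] If $U$ is a unit tangent vector to the $S^1_u$-orbits and $\nu$ is the normal plane of $\Sigma$, then
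\[
\int_Y(2+f)\,|\Ric|^2e^{-f}>0\qquad\mbox{and}\qquad \Ric(U,U)>\tr_\nu\Ric\quad\mbox{on }\Sigma .
\]
\end{itemize}
Let $\Z_n$ be the subgroup of order $n$ in $S^1_u$.

\begin{thm}\label{th:1}
Assume that (A), (B) and (C) hold. Then for every sufficiently large $n$ there is a shrinker $(M_n,g_n)$ of dimension $d+1$ with the following properties.
\begin{enumerate}
\item The manifold $M_n$ is obtained from $(Y/\Z_n)\times\R$ by a surgery along $(\Sigma/\Z_n)\times\{0\}$. In particular it has two ends.
\item Both ends have quadratic curvature decay and Euclidean volume growth.
\item As $n\to\infty$, the lifts of $g_n$ converge to $g_Y+dz^2$ on compact subsets of $(Y\times\R)\setminus(\Sigma\times\{0\})$.
\item Near the surgery, suitable rescalings of $g_n$ converge to the product of the Schwarzschild metric with $\R^{d-3}$.
\end{enumerate}
\end{thm}

The second inequality in (C) fails if $Y$ is Einstein. Products of non-isometric factors violate (B), and a compact K\"ahler shrinker has no free circle action. A different kind of cross-section is therefore needed.

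\begin{thm}\label{th:2}
There is a compact shrinker $Y$ of dimension seven satisfying (A), (B) and (C). It is not Einstein, and its universal cover is not a Riemannian product.
\end{thm}

\begin{cor}
In dimension $8$, and in every dimension at least $10$, there is a shrinker with two ends that is not isometric to a product $Y'\times\R$.
\end{cor}

Indeed, $M_n$ and its products with round spheres have two ends and volume growth of order eight, whereas a product $Y'\times\R$ with two ends has linear volume growth. The question is not settled here in dimensions $4$ to $7$ or in dimension $9$. Theorem~\ref{th:2} also bears on the problem of finding compact non-Einstein shrinkers that do not come from K\"ahler geometry \cite{cao}; we know of no earlier example.

Several ingredients have precedents. Surgery on short circles was used for positive Ricci curvature by Sha and Yang \cite{sy}, and black hole metrics were used for Dehn filling by Anderson \cite{an}. Related ideas appear in the recent constructions of positive Einstein four-manifolds \cite{oz,ls,cs}. The manifold $Y$ is a slightly twisted product, in the manner of the torus bundles of Wang and Ziller \cite{wz} and the solitons of Koiso \cite{ko2}. The proof of the linear estimate by contradiction in weighted spaces follows the scheme of \cite{bp}.

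\section{Examples}

This section proves Theorem~\ref{th:2}. From the rest of the paper it uses only the notation and the standard identities of Section~\ref{sec:op}. Error terms are understood in $C^k$ for every $k$.

\paragraph*{The teardrop.} For $0<c_0<1$ the function $\Theta(f):=1+f-c_0e^f$ is positive between two zeros $f_-\in(-1,0)$ and $f_+>0$. The metric
\[
g_K:=\Theta^{-1}df^2+\Theta\,d\theta^2
\]
has scalar curvature $R_K=c_0e^f$ and satisfies $\nabla^2f=\frac12(1-R_K)g_K$, $|\nabla f|^2=\Theta$ and $\Delta_ff=-f$. This is Hamilton's orbifold shrinker $K$ \cite{ha}. Since $\Theta'(f_\pm)=-f_\pm$, it is smooth at $f_\pm$ if $\theta$ has period $\ell_\pm:=4\pi/|f_\pm|$. We call a $\theta$-invariant tensor on $K$ smooth if it is smooth near each pole for the corresponding period. Integrals over $K$ are taken per unit of $\theta$.

As $c_0\to0$ we have $f_-\to-1$ and $f_+\to\infty$. Fix $c_0$ so that $f_-<-\frac12$ and $q:=f_+/|f_-|$ is an integer greater than $1$. Using $\int fe^{-f}df=0$, we find
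\[
I_1:=\int f^3e^{-f}df=\int f(f^2-f_-^2)e^{-f}df>0,\qquad
I_2:=\int fe^{f}df=\int f(e^{2f}-1)e^{-f}df>0 .
\]
For the first inequality, pair $f$ with $-f$ on $[f_-,|f_-|]$. Integration by parts also gives $\int f\Theta e^{-f}df=\frac12I_1$.

\paragraph*{The twisted product.} Let $g_1,g_2$ be the metrics of curvature $\frac34$ on the factors of $S^2\times S^2$, with area forms $\omega_1,\omega_2$ and common area $A_0$. Put $\kappa:=2^{-1/2}$. For positive integers $p$ and $j$ set
\[
\delta:=\frac{\ell_+}{A_0j},\qquad \Lambda:=\frac{A_0\kappa}{pj}\,\Z\times A_0\delta\,\Z,\qquad
u:=(0,A_0\delta),\qquad v_\pm:=\Big(\frac{A_0\kappa}{pj},\ell_\pm\Big).
\]
Both $(u,v_+)$ and $(u,v_-)$ are bases of $\Lambda$. Since $A_0(\kappa,\pm\delta)\in\Lambda$, there is a principal $\R^2/\Lambda$-bundle $Q\to S^2\times S^2$ with a connection form $(\eta,\zeta)$ such that
\[
d\eta=\kappa(\omega_1+\omega_2),\qquad d\zeta=\delta(\omega_1-\omega_2).
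\]
Let $Y$ be the closed $7$-manifold obtained from $Q\times[f_-,f_+]$ by collapsing, at $f_\pm$, the circle generated by $v_\pm$.

Let $G_0$ be the group of connection-preserving automorphisms of $Q$ covering $SO(3)\times SO(3)$. A simultaneous reflection of both spheres lifts to a map $\iota$ that changes the sign of $(\eta,\zeta)$. With the circles generated by $u$ and $v_-$, and with $\Sigma:=\{f=f_-\}$, condition (A) holds for every $G$-invariant metric.

Define $A(f):=\lambda e^f+\lambda'$ by requiring $A(f_\pm)=-A_0^2\kappa/(p\,\ell_+\ell_\pm)$. The constant $\lambda$ is non-zero, independent of $j$, and of order $1/p$. We fix $p$ so that $\lambda^2I_2<2I_1$, and we shall take $j$ large. The form $\eta_\delta:=\eta+\delta A\zeta$ annihilates $v_\pm$ at $f_\pm$, while $\zeta(v_\pm)=\ell_\pm$. Replacing $d\theta$ by $\zeta$ in tensors on $K$, we therefore obtain a smooth metric on $Y$:
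\[
g_\delta:=g_N+g_K,\qquad g_N:=g_1+g_2+\eta_\delta^2 .
\]

The $G$-invariant vector fields are multiples of $\partial_f$. The $G$-invariant symmetric tensors are
\[
y_0\,\eta_\delta^2+y_1g_1+y_2g_2+\eta_\delta\odot(y_3\,d\theta)+h_K,
\]
where the functions $y_0,y_1,y_2$, the form $y_3\,d\theta$ and the diagonal tensor $h_K$ are smooth and $\theta$-invariant on $K$. This description does not depend on $\delta$. In local trivializations the construction makes sense for every real $\delta$, so all natural operators act on these fixed spaces and depend smoothly on $\delta$. At $\delta=0$ the geometry is locally that of the shrinker $N\times K$, where $N$ is the homogeneous Einstein circle bundle over $S^2\times S^2$.

Every invariant metric can be written as
\[
g=e^{2x_0}(\eta+\mathcal A\zeta)^2+e^{2x_1}g_1+e^{2x_2}g_2+\bar g,
\]
with $\bar g$ a metric on $K$. Put $x:=x_0+2x_1+2x_2$, $\varphi:=|\partial_\theta|_{\bar g}$ and $\kappa_{1,2}:=\kappa\pm\delta\mathcal A$, and define $B$ by $d\mathcal A\wedge d\theta=B\,\mathrm{vol}_{\bar g}$. Let $U$ be the unit vector in the direction of $(1,0)\in\R^2$. Let $\Pi\cong TK$ be the plane orthogonal to $U$ and to the two spheres, with radial and angular unit vectors $E_1,E_2$. The submersion formulas \cite[Chapter 9]{be} give the non-zero components of the Ricci tensor:
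\begin{equation}\label{eq:ric}
\begin{aligned}
\Ric(U,U)&=-\Delta x_0-\langle\nabla x,\nabla x_0\rangle+\tfrac12e^{2x_0}\big(B^2+\kappa_1^2e^{-4x_1}+\kappa_2^2e^{-4x_2}\big),\\
\Ric(U_i,U_i)&=-\Delta x_i-\langle\nabla x,\nabla x_i\rangle+\tfrac34e^{-2x_i}-\tfrac12e^{-4x_i}\big(\kappa_i^2e^{2x_0}+\delta^2\varphi^2\big),\\
\Ric(U,E_2)&=-\tfrac12e^{-x-x_0}E_1\big(e^{x+2x_0}B\big)+\tfrac12\delta\varphi e^{x_0}\big(\kappa_1e^{-4x_1}-\kappa_2e^{-4x_2}\big),\\
\Ric|_\Pi&=\Ric_{\bar g}-\nabla^2x-dx_0^2-2dx_1^2-2dx_2^2-\tfrac12e^{2x_0}B^2\bar g
+\tfrac12\delta^2\varphi^4\big(e^{-4x_1}+e^{-4x_2}\big)d\theta^2 .
\end{aligned}
\end{equation}
Here $U_i$ is a horizontal unit vector over the $i$-th sphere, and derivatives refer to $\bar g$.

Apply this to $g^w:=e^{2w}g_N+g_K$ and $X^w:=\nabla f+5\nabla w$, where $w=w(f)$ is bounded. Then $B=\delta\lambda e^f$, and $\frac12\Lie_{X^w}g^w(U,E_2)=\frac12e^wB\,E_1(f+5w)$ cancels the leading part of $\Ric(U,E_2)$. Writing $\tr_N$ for the trace over $\Pi^\perp$, we get
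\begin{align}
E(g^w,X^w)&=\big(-e^{2w}\Delta_fw+\tfrac12(1-e^{2w})\big)g_N+O(\|\nabla w\|^2+\delta^2),\label{eq:E1}\\
\tr_NE(g^w,X^w)&=-5\Delta_fw+\tfrac52(e^{-2w}-1)-2\delta^2\Theta e^{-4w}+\tfrac12\delta^2\lambda^2e^{2f+2w}+O(\delta^4).\label{eq:E2}
\end{align}

\paragraph*{The spectrum of the product.} At $\delta=0$ the operator $L_0=\Delta_f+2\Rm$ on invariant tensors splits into three parts. We use the Sturm--Liouville fact that an eigenfunction with exactly one zero is the second one.

On tensors tangent to $N$ it is $L_N+\Delta_f$. Linearizing \eqref{eq:ric} with constant $x_i$ shows that
\[
L_N(y_0,y_1,y_2)=\big(y_1+y_2-y_0,\ \tfrac12(y_0+y_1),\ \tfrac12(y_0+y_2)\big),
\]
with eigenvalues $1,\frac12,-\frac32$. The two largest eigenvalues of $\Delta_f$ on functions of $f$ are $0$ and $-1$, with eigenfunctions $1$ and $f$.

On mixed tensors $L_0$ is $\Delta_f-\frac12$, which is negative.

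On tensors on $K$ it is $\Delta_f-R_K<0$ for the trace-free part and $\Delta_f+R_K$ for the trace. The first two eigenfunctions of the latter are $R_K$ and $1-R_K$, with eigenvalues $1$ and $0$.

Thus the non-negative eigenvalues of $L_0$ are $1$, with eigenspace spanned by $g_N$ and $\Ric_K$; then $\frac12$; and finally $0$, with eigenspace spanned by $fg_N$ and $\nabla^2f$. The element $fg_N$ is the analogue of Koiso's infinitesimal Einstein deformation of a product \cite{ko1}.

\paragraph*{Perturbation to a shrinker.} Put $h:=(e^{2\beta f}-1)g_N+h'$ with $\beta\in\R$ and $h'\perp\ker L_0$, and consider the equation
\begin{equation}\label{eq:LS}
E\big(g_\delta+h,\ (1+b)\nabla f-W_{g_\delta}(h)\big)=F\,fg_N ,\qquad b,F\in\R .
\end{equation}
At the origin its linearization in $(h',b,F)$ is $-\frac12L_0h'+b\nabla^2f-Ffg_N$, an isomorphism between H\"older spaces. So \eqref{eq:LS} has a small solution $(h',b,F)$ depending smoothly on $(\delta,\beta)$.

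When $h'=0$ and $b=0$, the metric is $g^{\beta f}$ and the vector field is $X^{\beta f}+O(\beta^2)$. The last term is tangent to $K$ and changes $\tr_NE$ only by $O(\beta^3)$. By \eqref{eq:E1}, the solution $(h',b,F)$ is $O(\beta^2+\delta^2)$. Pairing \eqref{eq:LS} with $fg_N$ and using \eqref{eq:E2} then yields
\[
5F\int f^2e^{-f}df=(5\beta^2-\delta^2)I_1+\tfrac12\delta^2\lambda^2I_2+O(|\beta|^3+|\delta|^3).
\]
By our choice of $p$, for small $\delta>0$ the function $F$ has a zero $\beta$ with
\begin{equation}\label{eq:beta}
5\beta^2=\delta^2\Big(1-\frac{\lambda^2I_2}{2I_1}\Big)+O(\delta^3),\qquad |\partial_\beta F|\ge c\,\delta .
\end{equation}
Invariant vector fields are gradients. Hence for large $j$ the metric $g_Y:=g_\delta+h$ is a shrinker on $Y$, with potential $f_Y=f+O(\delta)$. It is not Einstein, since $\nabla^2f_Y$ is close to $\nabla^2f$.

\paragraph*{Verification of the hypotheses.} Condition (C) holds at $\delta=0$, and so for small $\delta$. Indeed, $|\Ric|^2=\frac54+\frac12R_K^2$ is increasing in $f$, and on $\Sigma$ we have $\Ric(U,U)=\frac12$ and $\tr_\nu\Ric=1+f_-<\frac12$.

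The eigenvalues and spectral projections of $L_Y$ converge to those of $L_0$ as $\delta\to0$. Since $L_Y\nabla^2f_Y=0$ and $L_Y\Ric=\Ric$, condition (B) follows once we show that neither $0$ nor $1$ is a double eigenvalue for small $\delta$.

Suppose that $0$ is double along a sequence $\delta\to0$. Then $\ker L_Y$ contains a tensor $k=fg_N+o(1)$, and $\dv_{f_Y}k=o(1)$. Differentiating \eqref{eq:LS} in $\beta$ gives, with $\dot h:=\partial_\beta h$,
\[
-\tfrac12L_Y\dot h+\tfrac12\Lie_{Z'}g_Y=(\partial_\beta F)fg_N,\qquad
Z':=W_{g_Y}(\dot h)-W_{g_\delta}(\dot h)+(\partial_\beta b)\nabla f=O(\delta).
\]
Pairing with $k$ gives $\partial_\beta F=o(\delta)$, which contradicts \eqref{eq:beta}.

For the eigenvalue $1$ we use two functionals on invariant metrics,
\[
\mathcal S(g):=\int_K\mathrm{vol}_{\bar g},\qquad \mathcal J(g):=\int_K\tr_\Pi\Ric\ \mathrm{vol}_{\bar g}.
\]
Both are unchanged by the flows of invariant vector fields, and $D\mathcal S(h)=\frac12\int\tr_\Pi h$. Hence $D\mathcal S(E(g,X))=\frac12(\mathcal J-\mathcal S)$ for all invariant $(g,X)$. Differentiating this identity at the shrinker gives
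\begin{equation}\label{eq:DJ}
D\mathcal J(h)=D\mathcal S(h-L_Yh).
\end{equation}
On the other hand, by \eqref{eq:ric} and the Gauss--Bonnet formula,
\[
\mathcal J=\mathrm{const}-\int_K\Big(|\nabla x_0|^2+2|\nabla x_1|^2+2|\nabla x_2|^2+e^{2x_0}B^2-\tfrac12\delta^2\varphi^2(e^{-4x_1}+e^{-4x_2})\Big)\mathrm{vol}_{\bar g}.
\]
At $g_Y$ we have $x_i=\beta f+O(\delta^2)$ and $B=\delta\lambda e^f+O(\delta^2)$, so the functional $D\mathcal J$ is $O(\delta)$. In the direction $g_N$, the variation of each $x_i$ is $\frac12-\beta f+O(\delta^2)$, and the variations of $B$ and $\bar g$ are $O(\delta^2)$. Together with \eqref{eq:beta} this gives
\begin{equation}\label{eq:mass}
\begin{aligned}
D\mathcal J(g_N)&=\int\big((10\beta^2-2\delta^2)\Theta-\delta^2\lambda^2e^{2f}\big)df+O(\delta^3)\\
&=-\delta^2\lambda^2\int\Big(\frac{I_2}{I_1}\Theta+e^{2f}\Big)df+O(\delta^3).
\end{aligned}
\end{equation}

Now take $e^{2w}=e^{2\beta f}+s$ in \eqref{eq:E1}. The right side becomes $-\frac s2g_N+O(\delta^2)$, smoothly in $s$. At $s=0$ we have $\partial_sX^w=-5\beta\nabla f+O(\delta^2)$ and $W_{g_Y}(g_N)=O(\delta^2)$. Differentiating in $s$ therefore shows that
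\[
(L_Y-1)k'=O(\delta^2),\qquad k':=g_N-10\beta\,\nabla^2f_Y .
\]
If $1$ were a double eigenvalue, the rest of the spectrum would lie at a uniform distance from it. Then $k'=k+O(\delta^2)$ with $L_Yk=k$, and $D\mathcal J(k)=0$ by \eqref{eq:DJ}. Since $D\mathcal J(\nabla^2f_Y)=0$, we would get $D\mathcal J(g_N)=O(\delta^3)$, contradicting \eqref{eq:mass}. This proves (B).

Finally, suppose that the universal cover of $Y$, which is compact, is a product. Its de Rham factors are compact shrinkers, so none has dimension one. As $7$ is prime, two different dimensions occur. The sum of the Ricci tensors of the factors of one given dimension is then an invariant eigentensor with eigenvalue $1$ that is not a multiple of $\Ric$. This contradicts (B) and completes the proof of Theorem~\ref{th:2}. \qed

\section{The Building Blocks of the Gluing Construction}

From now on $Y$ is any compact shrinker satisfying (A), (B) and (C). The approximate solution is made from two pieces, a slightly opened cylinder and the Schwarzschild metric. This section describes them and determines their Jacobi fields.

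\subsection{The Soliton Operator and its Jacobi Fields}\label{sec:op}

For a metric $g$, a vector field $X$ and a symmetric tensor $h$, put
\[
E(g,X):=\Ric_g+\tfrac12\Lie_Xg-\tfrac12g,\qquad W_g(h):=\dv h-\tfrac12\nabla\tr h .
\]
With $\Delta_L$ the Lichnerowicz Laplacian, the variation formula for the Ricci tensor reads
\begin{equation}\label{eq:lin}
\frac{d}{ds}\Big|_{s=0}E\big(g+sh,X-sW_g(h)\big)=-\tfrac12\big(\Delta_Lh-\Lie_Xh+h\big).
\end{equation}
On a shrinker with $X=\nabla f$ the right side is $-\frac12Lh$, where $L:=\Delta_f+2\Rm$. This operator is self-adjoint for the weight $e^{-f}$, and we call the elements of its kernel \emph{Jacobi fields}. Writing $\dv_fh:=e^f\dv(e^{-f}h)$, one has the standard identities
\[
L\Ric=\Ric,\qquad L\nabla^2f=0,\qquad \dv_f\Ric=0,\qquad \dv_f\nabla^2f=-\tfrac12df,
\]
and $\Delta_ff=-f$ when $\int fe^{-f}=0$.

We shall solve $E(g,X)=0$ without requiring $X$ to be a gradient. This suffices because of a theorem of Naber \cite{na}: \emph{if $g$ is complete with bounded curvature and $E(g,X)=0$ for a complete vector field $X$, then $g$ is a gradient shrinker.}

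\subsection{The Opened Cylinder}

\paragraph*{Definition and basic properties.} Let $Z$ be the gradient of $f$ on $Y$. For $s>-1$, let $\phi_s$ be the flow of $Z$ for time $-\log(1+s)$, and put $\gamma_s:=(1+s)\phi_s^*g_Y$. Then
\[
\partial_s\gamma_s=2\Ric(\gamma_s),\qquad \Lie_Z\gamma_s=\gamma_s-2(1+s)\Ric(\gamma_s).
\]
Write $\mathsf r_s$ for the Ricci endomorphism of $\gamma_s$ and $R_s$ for its trace. For small $\alpha\ge0$ take $s=s(z):=\alpha(z^2-2)$ and define, on $Y\times\R$,
\[
g_\alpha:=dz^2+\gamma_{s(z)},\qquad X_\alpha:=Z+\big(\tfrac z2+s'R_s\big)\partial_z .
\]

The slices have shape operator $S=s'\mathsf r_s$. The tangential, mixed and normal parts of $\Ric(g_\alpha)$ are
\[
\mathsf r_s-S'-(\tr S)S,\qquad -\tfrac12s'dR_s,\qquad -(\tr S)'-|S|^2 .
\]
Those of $\frac12\Lie_{X_\alpha}g_\alpha-\frac12g_\alpha$ are
\[
-(1+s)\mathsf r_s+(\tfrac z2+\tr S)S,\qquad \tfrac12s'dR_s,\qquad (\tr S)' .
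\]
Since $s''-\frac z2s'+s=0$, we obtain the exact formula
\begin{equation}\label{eq:cone}
E(g_\alpha,X_\alpha)=-4\alpha^2z^2\big(\gamma_s(\partial_s\mathsf r_s\,\cdot,\cdot)+|\mathsf r_s|^2dz^2\big).
\end{equation}

\paragraph*{Analytic properties of the Jacobi operator.} Let $L$ be the Jacobi operator of the cylinder $g_0$, and put $dm:=e^{-f-z^2/4}d\mathrm{vol}_{g_0}$. From now on \emph{invariant} means invariant under $G$ and under $z\mapsto-z$.

\begin{prop}\label{prop:cyl}
(i) The invariant Jacobi fields of the cylinder with polynomial growth are spanned by
\[
k_0:=(z^2-2)\Ric_Y,\qquad k_1:=\nabla^2f,\qquad k_2:=dz^2 .
\]
(ii) Let $h(t)$, $t\le0$, be a $G$-invariant solution of $\partial_th=\Delta_Lh$ on the Ricci flow $\gamma_{-t}+dx^2$. If $|h|\le C(1-t)^{-3/2}$, then $h=0$.
\end{prop}

\begin{proof}
The operator $\mathcal O:=\partial_z^2-\frac z2\partial_z$ has eigenvalues $-i/2$, whose eigenfunctions are the Hermite polynomials of degree $i$. On the tangential, mixed and normal components, $L$ acts as $L_Y+\mathcal O$, $\Delta_f+\mathcal O$ and $\Delta_f+\mathcal O$. For an invariant tensor these components are respectively even, odd and even in $z$. So (i) follows from (B) by separation of variables.

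For (ii), undo the self-similar motion and put $\tau:=-\log(1-t)$. This gives a solution of $\partial_\tau h=Lh$ with $|h|\le Ce^{3\tau/2}$. Let $\lambda_1<\frac32$ be the largest eigenvalue in (B). The function $m(z,\tau):=\int_Y|h|^2e^{-f}$ is bounded and satisfies $\partial_\tau m\le\mathcal Om+2\lambda_1m$. By the maximum principle, $m(\cdot,\tau)\le Ce^{2\lambda_1T}e^{3(\tau-T)}$ for every $T>0$. Hence $m=0$.
\end{proof}

The weighted divergences of $k_0,k_1,k_2$ are $0$, $-\frac12df$ and $-\frac z2dz$. Note that $f$ is not constant, by (C).

\subsection{The Schwarzschild Neck}

\paragraph*{Definition and basic properties.} The Riemannian Schwarzschild metric of mass $\eps$ is
\[
\Big(\frac{1-\eps/2r}{1+\eps/2r}\Big)^2d\psi^2+\Big(1+\frac{\eps}{2r}\Big)^4|dx|^2,\qquad x\in\R^3,\quad r=|x|\ge\eps/2,\quad \psi\in\R/8\pi\eps\Z .
\]
It is a complete Ricci-flat metric on $\R^2\times S^2$. The circles close up smoothly on the \emph{horizon} $r=\eps/2$. For $\eps=1$ it can also be written as $V^2d\psi^2+V^{-2}d\rho^2+\rho^2g_{S^2}$ with $V^2=1-2/\rho$. Let $\theta$ be the angle around the $x_3$-axis.

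\paragraph*{Analytic properties of the Jacobi operator.} The main step in the next proof is a linearized form of the black hole uniqueness argument of Israel and Robinson \cite{is,ro}.

\begin{prop}\label{prop:neck}
Let $h$ be a symmetric tensor on the Schwarzschild manifold with $\Delta_Lh=0$ and $|h|\le Cr^{-1/2}$. Assume that $h$ is invariant under translations of $\psi$ and $\theta$, under $x_3\mapsto-x_3$, and under $(\psi,\theta)\mapsto(-\psi,-\theta)$. Then $h=0$.
\end{prop}

\begin{proof}
Take $\eps=1$. The function $\tr h$ and the form $\dv h$ are harmonic and decay, so they vanish by the maximum principle. Thus $h$ solves the linearized Ricci-flat equation. The parts of $h$ that are odd and even under $\psi\mapsto-\psi$ can be treated separately.

The odd part is $2y\,|\partial_\theta|^2d\theta\,d\psi$, where $y$ is smooth and $y=O(V^2)$ at the horizon. Its equation is $\dv(|\partial_\theta|^2V^{-2}\nabla y)=0$. The Cartesian components of $h$ have Euclidean Laplacian $O(r^{-7/2})$, so
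\begin{equation}\label{eq:asym}
h=c/r+O(r^{-3/2})
\end{equation}
for a constant matrix $c$, with corresponding estimates for derivatives. In particular $y=O(r^{-2})$. Multiplying the equation by $y$ and integrating by parts gives $y=0$.

Assume now that $h$ is even. Then $\dv h=0$ and $\tr h=0$ force $c=0$ in \eqref{eq:asym}. The tensor $h$ is an infinitesimal deformation of the three-dimensional static equations $V\Ric=\nabla^2V$, $\Delta V=0$. For any solution of these with $\nabla V\neq0$, Bochner's formula gives
\[
V\dv\Big(V^{-1}\nabla\big(\mathsf w^{1/4}+\tfrac12V^2\big)\Big)=\tfrac14\mathsf w^{-3/4}\Big(\frac{|\nabla^\top\mathsf w|^2}{4\mathsf w}+2|\mathsf b|^2\Big).
\]
Here $\mathsf w:=|\nabla V|^2$, the symbol $\top$ denotes the part tangent to the level sets of $V$, and $\mathsf b$ is the trace-free part of $(\nabla^2V)^\top$.

For the Schwarzschild metric, $\mathsf w^{1/4}+\frac12V^2$ is constant while $\nabla^\top\mathsf w$ and $\mathsf b$ vanish. So the first variation $y$ of $\mathsf w^{1/4}+\frac12V^2$ satisfies $\dv(V^{-1}\nabla y)=0$. It tends to zero at infinity by \eqref{eq:asym}. It also vanishes on the horizon, where $V=0$ and $|\nabla V|=\frac14$ for every smooth circle-invariant metric. Hence $y=0$.

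Define a vector field $\xi=\xi^\rho\partial_\rho+\xi^\top$ by
\[
\xi^\rho=\tfrac12\rho^2h_{\psi\psi},\qquad \rho^2g_{S^2}(\partial_\rho\xi^\top,\cdot)=h(\partial_\rho,\cdot)^\top-V^{-2}d^\top\xi^\rho,
\]
with $\xi^\top\to0$ as a field on $S^2$ when $\rho\to\infty$. It is smooth across the horizon, because $h_{\psi\psi}/V^2$ and $h(\partial_\rho,\cdot)^\top$ are smooth in $\rho\ge2$. It has the symmetries of $h$, and $|\xi|=O(r^{1/2})$.

The deformation $h-\Lie_\xi g$ leaves $V$ unchanged and has no mixed components. Since $y=0$, it leaves $|\nabla V|$ unchanged as well. It therefore equals $\rho^2\mathsf q(\rho)$, where $\mathsf q(\rho)$ is a tensor on $S^2$ tending to zero at infinity. The equation $\Delta V=0$ shows that the mean curvature of the level sets is unchanged, so $\partial_\rho\mathsf q$ is trace-free. The Codazzi equation, together with $V\Ric(\nabla V,\cdot)^\top=\frac12d^\top\mathsf w$, shows that it is divergence-free. Such tensors on $S^2$ vanish. Hence $\mathsf q=0$ and $h=\Lie_\xi g$.

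Finally, $\Delta\xi=W(h)=0$. The Cartesian components of $\xi$ have Euclidean Laplacian $O(r^{-5/2})$, so $\xi$ tends to a constant vector. That vector is zero by symmetry, and the maximum principle gives $\xi=0$.
\end{proof}

\section{The Approximate Solution}

Let $\ell$ be the length of the $S^1_u$-orbits in $\Sigma$. By (C), the constants
\[
c_1:=32\sqrt\pi\int_Y(2+f)|\Ric|^2e^{-f},\qquad c_2:=\ell\int_\Sigma\big(\Ric(U,U)-\tr_\nu\Ric\big)e^{-f}
\]
are positive. We tie the opening of the cylinder to the order of the cyclic group by setting
\[
\alpha^2=a/n,\qquad a\in I:=[c_2/2c_1,\ 2c_2/c_1].
\]
Unless stated otherwise, constants are independent of $n$ and of $a\in I$.

\subsection{Adapted Local Coordinates}

Let $P:=\Sigma\times\{0\}$. In the Riemannian quotient of $(Y\times\R,g_\alpha)$ by $S^1_u$, the submanifold $\bar P:=P/S^1_u$ has codimension three. Use the normal exponential map to identify a neighbourhood of $\bar P$ with the set $r=|x|\le2r_0$ in its normal bundle $\nu\oplus\R\partial_z$, where $r_0$ is small and fixed. Let $\mathcal T\subset\{|z|<1\}$ be the preimage of this neighbourhood. Horizontal transport along radial segments identifies $\mathcal T$ with the pull-back of the circle bundle $P\to\bar P$.

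Let $\vartheta$ be the pull-back to $\mathcal T$ of the unit $1$-form dual to the circle orbits of $P$. Let $Dx$ be the covariant differential of $x$ for the normal connection, and $g_{\bar P}$ the metric of $\bar P$. Then
\[
g_{\rm mod}:=\vartheta^2+|Dx|^2+g_{\bar P}
\]
is a smooth invariant metric on $\mathcal T$ that agrees with $g_\alpha$ along $P$.

\subsection{Construction of the Approximate Solution}

Divide by $\Z_n$, and define $\eps$ so that the circles in $P/\Z_n$ have length $8\pi\eps$. Thus $n\eps\to\ell/8\pi$. Remove the region $r<\eps/2$ and collapse the circles over $r=\eps/2$. This produces a smooth manifold $M_n$, whose central part is a bundle over $\bar P$ with fibre $D^2\times S^2$. On that part,
\[
g_{\rm neck}:=\Big(\frac{1-\eps/2r}{1+\eps/2r}\Big)^2\vartheta^2+\Big(1+\frac\eps{2r}\Big)^4|Dx|^2+g_{\bar P}
\]
is a smooth invariant metric.

Let $\chi$ be a cut-off function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The \emph{approximate solution} is the invariant pair
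\begin{align*}
\tilde g&:=g_\alpha+\chi(r/r_0)(g_{\rm neck}-g_{\rm mod})-\chi(r/\eps)(g_\alpha-g_{\rm mod}),\\
\tilde X&:=(1-\chi(r/\eps))X_\alpha .
\end{align*}
It equals $(g_{\rm neck},0)$ for $r\le\eps$ and $(g_\alpha,X_\alpha)$ outside $\mathcal T$. On the region $r>\eps/2$ we identify invariant tensors with their lifts to $Y\times\R$.

\section{The Analysis}

\subsection{Deformations of the Approximate Solution}

Of the three Jacobi fields in Proposition~\ref{prop:cyl}, the last two come from diffeomorphisms and can be absorbed by changing the vector field. The first will be dealt with by the choice of $a$.

Fix an even function $\mu(z)\ge0$, smooth, not identically zero, and supported in $1<|z|<2$. Put $Z_1:=\mu Z$ and $Z_2:=\mu z\partial_z$. For an invariant tensor $h$ and $b=(b_0,b_1,b_2)\in\R^3$, define
\[
\Phi(h,b):=E\big(\tilde g+h,\ \tilde X-W_{\tilde g}(h)+b_1Z_1+b_2Z_2\big)-b_0\,\mu k_0 .
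\]
We seek a zero of $\Phi$ with $b_0=0$. By \eqref{eq:lin}, the linearization of $\Phi$ at the origin is
\[
\mathcal D(h,b)=-\tfrac12\tilde Lh+\tfrac12\Lie_{b_1Z_1+b_2Z_2}\tilde g-b_0\,\mu k_0,\qquad \tilde Lh:=\Delta_Lh-\Lie_{\tilde X}h+h .
\]

\subsection{Function Spaces and Norms}

Define a length scale $\sigma$ and a weight $\varpi$ by
\[
\sigma:=r,\quad\varpi:=r^{-1/2}\quad\mbox{in }\mathcal T;\qquad
\sigma:=(1+\alpha z^2)^{1/2},\quad\varpi:=\Big(\frac{1+z^2}{1+\alpha z^2}\Big)^{3/2}\quad\mbox{elsewhere}.
\]
Observe that
\begin{equation}\label{eq:supw}
\sup\varpi\le C(\eps^{-1/2}+\alpha^{-3/2})\le Cn^{3/4}.
\end{equation}
After the short circle is unwrapped where necessary, $\tilde g$ has uniformly bounded geometry at the scale $\sigma$. Let $|h|_{k}(y)$ be the scale-invariant $C^{k,1/2}$ norm of $h$ on the ball of radius $c\,\sigma(y)$ about $y$, for a small fixed $c$. Put
\[
\|h\|:=\sup\varpi^{-1}|h|_2,\qquad \|F\|':=\sup\sigma^2\varpi^{-1}|F|_0 .
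\]
Let $\mathcal B'$ be the space of invariant tensors with $\|F\|'<\infty$. Let $\mathcal B$ be the space of invariant tensors with $\|h\|<\infty$ and
\begin{equation}\label{eq:orth}
\int\mu\,\langle h,k_i\rangle_{g_0}\,dm=0,\qquad i=0,1,2 .
\end{equation}

We claim the uniform Schauder estimate
\begin{equation}\label{eq:sch}
\|h\|\le C\big(\|\tilde Lh\|'+\sup\varpi^{-1}|h|\big).
\end{equation}
For $|z|\le2$ this is the usual elliptic estimate. On the ends $\tilde X$ is unbounded, and we use the associated parabolic equation instead. For $t<0$ put $\Xi_t(y,x):=(\phi_{-t-1}(y),x/\sqrt{-t})$ and $\hat h(t):=-t\,\Xi_t^*h$. Then
\[
\hat g_\alpha(t)=dx^2+\gamma_{\hat s},\qquad 1+\hat s=\alpha x^2-(1-2\alpha)t,
\]
and with respect to this metric
\begin{equation}\label{eq:par}
\partial_t\hat h-\Delta_L\hat h+\Lie_{\hat\xi}\hat h=-\Xi_t^*(\tilde Lh),\qquad\hat\xi:=2\alpha xR_{\hat s}\,\partial_x .
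\end{equation}

Given $|z_0|\ge2$, let $\sigma_0:=\sigma(z_0)$ and substitute
\begin{equation}\label{eq:resc}
x=z_0+\sigma_0x',\qquad t=-1+\sigma_0^2t' .
\end{equation}
Divide the metric by $\sigma_0^2$ and pull back by the fixed diffeomorphism $\phi_{\sigma_0^2-1}^{-1}$ of $Y$. On bounded sets in $(x',t')$ with $t'\le0$, the metric becomes $\gamma_{-t'}+dx'^2+O(\sqrt\alpha)$ and $\hat\xi$ becomes $O(\sqrt\alpha)$, with all derivatives. In these coordinates
\begin{equation}\label{eq:wt}
\varpi=\Big(\frac{x^2-t}{\alpha x^2-t}\Big)^{3/2}.
\end{equation}
For small $|x'|$ and $|t'|$ the corresponding points satisfy $|z|\ge1$, and $\varpi$ is comparable to $\varpi(z_0)$.

Now apply Brandt's interior estimate \cite{br}. For a uniformly parabolic equation with coefficients uniformly H\"older in space, it bounds the spatial $C^{2,1/2}$ norm of a solution by its supremum and by the supremum in time of the spatial $C^{0,1/2}$ norm of the right side. It applies to \eqref{eq:par} because the principal part is scalar, the coupling terms being absorbed by interpolation. This proves \eqref{eq:sch}.

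\subsection{The Linear Estimate}

\begin{prop}\label{prop:lin}
For large $n$ and every $F\in\mathcal B'$ there is a unique $(h,b)\in\mathcal B\times\R^3$ with $\mathcal D(h,b)=F$. It satisfies $\|h\|+|b|\le C\|F\|'$.
\end{prop}

\begin{proof}
We prove the estimate first. Suppose that it fails. Then along a sequence $n\to\infty$ there are pairs with $\|h_n\|+|b^n|=1$ and $\|\mathcal D(h_n,b^n)\|'\to0$. We pass to subsequences freely.

On compact subsets of $(Y\times\R)\setminus P$ the pairs converge to a solution of
\[
-\tfrac12Lh+\tfrac12\Lie_{b_1Z_1+b_2Z_2}g_0=b_0\,\mu k_0 .
\]
The limit has at most cubic growth and is $O(r^{-1/2})$ near $P$. Since $P$ has codimension three, the singularity is removable. Pairing with the divergence-free tensor $k_0$ gives $b_0=0$. Pairing with $k_1$ and $k_2$ then gives $b_1\int\mu|Z|^2dm=0$ and $b_2\int\mu z^2dm=0$. Hence $b=0$, and $h=0$ by Proposition~\ref{prop:cyl}(i) and \eqref{eq:orth}.

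Consequently $\|\tilde Lh_n\|'\to0$. By \eqref{eq:sch} there are points $y_n$ with $|h_n(y_n)|\ge c\,\varpi(y_n)$, and they leave every compact subset of $(Y\times\R)\setminus P$. Divide $h_n$ by $\varpi(y_n)$ and rescale lengths by $\sigma(y_n)$. In each of the following cases this produces a non-zero limit.

\medskip\noindent\textsc{Case 1.} Suppose that $r(y_n)/\eps$ is bounded.

\medskip
The limit solves $\Delta_Lh=0$ on the product of the Schwarzschild manifold with $\R^{d-3}$, and $|h|\le Cr^{-1/2}$. It is invariant under translations of $\R^{d-3}$, since $G_0$ is transitive on $\bar P$. The components with an index in $\R^{d-3}$ are therefore decaying harmonic functions or $1$-forms on the Schwarzschild manifold, and they vanish.

The remaining component has the symmetries required in Proposition~\ref{prop:neck}. They come from $S^1_u$, from $S^1_v$, from $z\mapsto-z$, and from an element of $\iota G_0$ fixing a point of $\Sigma$. So this component vanishes too, a contradiction.

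\medskip\noindent\textsc{Case 2.} Suppose that $r(y_n)\to0$ and $r(y_n)/\eps\to\infty$.

\medskip
The components of the limit are harmonic functions on $\R^3\setminus\{0\}$ bounded by $Cr^{-1/2}$. They vanish, again a contradiction.

\medskip\noindent\textsc{Case 3.} Suppose that $|z(y_n)|\to\infty$.

\medskip
Use \eqref{eq:par} and \eqref{eq:resc} with $z_0=z(y_n)$. Since $\sigma_0/z_0\to0$, every bounded set in $(x',t')$ with $t'\le0$ eventually corresponds to points on the end. By \eqref{eq:wt}, $\varpi/\varpi(z_0)\to(1-t')^{-3/2}$. The limit thus satisfies the hypotheses of Proposition~\ref{prop:cyl}(ii) and vanishes. This last contradiction proves the estimate.

\medskip
For existence, fix $n$ and $a$, and allow constants to depend on them. Since $\Lie_{\tilde X}\tilde g-\tilde g$ and the curvature are $O(\sigma^{-2})$, wherever $h\neq0$ we have
\[
\big(\Delta-\tilde X+C\sigma^{-2}-\mathsf p\big)|h|\ge-|(\tilde L-\mathsf p)h|
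\]
for every function $\mathsf p$. Take smooth positive functions equal to $2-|z|^{-1}$ and to $\log|z|$ for large $|z|$. For a suitable invariant $\mathsf p\ge0$ with compact support, the scalar operator on the left sends both to functions that are at most $-\sigma^{-2}$.

Using the first as a barrier, we solve Dirichlet problems on an exhaustion and obtain a bounded solution of $(\tilde L-\mathsf p)h=F$. The second shows that this solution is unique. By \eqref{eq:sch}, $\tilde L-\mathsf p$ is therefore an isomorphism from the space of invariant $h$ with $\|h\|+\|\tilde Lh\|'<\infty$ onto $\mathcal B'$. Multiplication by $\mathsf p$ is compact, so $\tilde L$ has index zero. Adding three parameters and the three constraints \eqref{eq:orth} preserves the index. As $\mathcal D$ is injective, it is surjective.
\end{proof}

\subsection{The Estimate of the Error of the Approximate Solution}

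\begin{prop}\label{prop:err}
We have $\|\Phi(0,0)\|'\le C/n$. For fixed $a$, the tensors $n\Phi(0,0)$ converge on compact subsets of $(Y\times\R)\setminus P$ to a tensor $\mathcal E_a$, and
\[
\int\langle\mathcal E_a,k_0\rangle\,dm=c_1a-c_2 .
\]
\end{prop}

\begin{proof}
Outside $\mathcal T$, formula \eqref{eq:cone} gives
\[
\sigma^2|E(g_\alpha,X_\alpha)|_0\le C\alpha^2(1+z^2)\sigma^{-2}\le C\alpha^2\varpi .
\]

In $\mathcal T$, work on a ball of radius comparable to $r$, rescaled to unit size, in a trivialization whose connection forms vanish at the base point in $\bar P$. There $g_\alpha$ is the Euclidean metric plus $O(r)$. Also $g_{\rm neck}-g_{\rm mod}=\mathsf S+O(\eps)$, where $\mathsf S=O(\eps/r)$ is the difference between the Schwarzschild and Euclidean metrics. Both of these are Ricci-flat. So for $2\eps\le r\le r_0$, the rescaled Ricci tensors of $\tilde g$ and $g_\alpha$ differ by $O(r\cdot\eps/r)+O(\eps)=O(\eps)$.

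For $r\ge r_0$ the two metrics themselves differ by $O(\eps)$.For $r\le2\eps$ the rescaled metric $\tilde g$ is within $O(\eps)$ of the Ricci-flat product of the Schwarzschild metric with $\R^{d-3}$.

The lower-order terms of $E$ obey the same bounds, as do all derivatives. Hence $r^2|\Phi(0,0)|_0\le C(\eps+\alpha^2)$ in $\mathcal T$, which proves the first assertion.

The limit is $\mathcal E_a=a\mathcal E'+\mathcal E''$, where $\mathcal E'$ is the coefficient of $\alpha^2$ in \eqref{eq:cone} at $s=0$. By \eqref{eq:lin},
\[
\mathcal E''=-\tfrac12LH+\tfrac12\Lie_{W(H)}g_0,\qquad H:=\chi(r/r_0)\,\frac{\ell}{4\pi r}\big(|Dx|^2-\vartheta^2\big).
\]

Since $|\mathsf r_s|^2=(1+s)^{-2}\phi_s^*|\Ric|^2$, at $s=0$ we have
\[
-\tr(\mathsf r_s\partial_s\mathsf r_s)=|\Ric|^2+\tfrac12Z|\Ric|^2 .
\]
Using $\Delta_ff=-f$ and $\int z^2(z^2-2)e^{-z^2/4}dz=16\sqrt\pi$, we get $\int\langle\mathcal E',k_0\rangle dm=c_1$.

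Next, pair $\mathcal E''$ with $k_0$ over $r>r_1$, integrate by parts, and let $r_1\to0$. Only boundary terms remain, because $Lk_0=0$ and $k_0$ is divergence-free. The terms of order $r^{-2}$ in $\dv H$ and $\frac12\nabla\tr H$ agree, so $W(H)=O(r^{-1})$ contributes nothing. The term $LH$ gives
\[
\int\langle\mathcal E'',k_0\rangle\,dm=-\frac\ell2\int_P\big\langle|Dx|^2-\vartheta^2,k_0\big\rangle e^{-f}
=\ell\int_\Sigma\big(\tr_\nu\Ric-\Ric(U,U)\big)e^{-f}=-c_2,
\]
where we used $k_0=-2\Ric_Y$ along $P$.
\end{proof}

\subsection{The Nonlinear Estimate}

Write $\mathbf x=(h,b)$, $\|\mathbf x\|:=\|h\|+|b|$ and $\mathcal Q(\mathbf x):=\Phi(\mathbf x)-\Phi(0)-\mathcal D\mathbf x$.

\begin{prop}\label{prop:non}
If $n$ is large and $\|\mathbf x\|,\|\mathbf x'\|\le n^{-7/8}$, then
\[
\|\mathcal Q(\mathbf x)-\mathcal Q(\mathbf x')\|'\le Cn^{3/4}\big(\|\mathbf x\|+\|\mathbf x'\|\big)\|\mathbf x-\mathbf x'\| .
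\]
\end{prop}

\begin{proof}
By \eqref{eq:supw} we have $|h|_2\le Cn^{-1/8}$, so $\tilde g+h$ is a metric. The unbounded field $\tilde X$ enters $\Phi$ only through $\Lie_{\tilde X}(\tilde g+h)$, which is affine in $h$. It therefore does not appear in $\mathcal Q$. Expressing the Ricci tensor through the difference of the Levi-Civita connections gives
\[
\mathcal Q=h*\nabla^2h+\nabla h*\nabla h+\tfrac12\Lie_{b_1Z_1+b_2Z_2}h,
\]
where the contractions have coefficients depending smoothly on $h$. The estimate follows from \eqref{eq:supw}.
\end{proof}

\subsection{The Conclusion of the Proof}

By Propositions~\ref{prop:lin}, \ref{prop:err} and \ref{prop:non}, for large $n$ the map
\[
\mathbf x\longmapsto-\mathcal D^{-1}\big(\Phi(0)+\mathcal Q(\mathbf x)\big)
\]
is a contraction of the ball of radius $n^{-7/8}$ in $\mathcal B\times\R^3$. Its fixed point $(h,b)$ solves $\Phi(h,b)=0$ and satisfies
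\[
\|h\|+|b|\le Cn^{-1},\qquad \|\mathcal Q(h,b)\|'\le Cn^{-5/4}.
\]
The equation is elliptic, so $h$ is smooth.

For fixed $n$, identify the manifolds for different values of $a$ by dilating $x$ near the neck. The approximate solutions then depend continuously on $a$ in $C^\infty_{\rm loc}$. If $a_i\to a$, a subsequence of the corresponding fixed points converges locally to a solution for $a$ that lies in the ball. By uniqueness this is the fixed point for $a$. Hence $b_0$ is a continuous function of $a\in I$.

Now fix $a$ and let $n\to\infty$. Along subsequences, $n(h,b)$ converges locally away from $P$ to a solution of
\[
\mathcal E_a-\tfrac12L\bar h+\tfrac12\Lie_{\bar b_1Z_1+\bar b_2Z_2}g_0=\bar b_0\,\mu k_0 .
\]
The tensor $\bar h$ has at most cubic growth, and $|\bar h|+r|\nabla\bar h|\le Cr^{-1/2}$ near $P$. It therefore produces no boundary terms when we pair the equation with $k_0$. Proposition~\ref{prop:err} gives
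\[
\lim_{n\to\infty}nb_0\int\mu|k_0|^2dm=c_1a-c_2 .
\]
The right side has opposite signs at the two endpoints of $I$. So for every large $n$ there is an $a\in I$ with $b_0=0$.

For this value of $a$, the metric $g_n:=\tilde g+h$ satisfies $E(g_n,X)=0$ with a vector field $X$ of linear growth. Since $|h|_2\le Cn^{-1/4}$ everywhere, $g_n$ is complete and uniformly equivalent to $\tilde g$, and $|\Rm(g_n)|\le C\sigma^{-2}$. By Naber's theorem it is a gradient shrinker.

On each end the slices of $\tilde g$ are isometric to $(1+\alpha(z^2-2))g_Y$ divided by $\Z_n$, and $\alpha>0$. This gives the curvature decay and the volume growth in (2). Statements (1), (3) and (4) follow from the construction of $\tilde g$ and the bound on $h$. The proof of Theorem~\ref{th:1} is complete. \qed

\end{document}
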